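# The Murty–Patankar conjecture and the Galois groups of Frobenius polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any abelian variety over a number field, with connected $\ell$-adic monodromy groups. We construct a reductive group $G/\mathbb Q$ whose base change to $\mathbb Q_\ell$ is the $\ell$-adic monodromy group of $A$ for a density one set of $\ell$. We show that almost every Frobenius polynomial of $A$ has the Weyl group of $G$ as its Galois group over the splitting field of $G$. This proves the Murty–Patankar conjecture on simple reductions. It also removes the Mumford–Tate conjecture from theorems of Zywina and of Costa–Lombardo–Voight.

## 1. Introduction

Let $A\ne0$ be an abelian variety over a number field $K$. Let $G_\ell$ be the Zariski closure of the image of $\rho_\ell:\mathrm{Gal}_K\to \mathrm{GL}(V_\ell A)$. **We assume throughout that the groups $G_\ell$ are connected.** By a theorem of Serre this holds after a finite extension of $K$. It implies that all endomorphisms of $A$ are defined over $K$.

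For a place $v$ of good reduction, let $N_v\subset\overline{\mathbb Q}$ be the splitting field of the Frobenius polynomial of the reduction $A_v$. "Almost all" means "outside a set of natural density zero".

### Previous results

Murty and Patankar [MP] conjectured that a simple $A$ has simple reduction at almost all $v$ if and only if $\mathrm{End}(A)$ is commutative (see [Zy1, Conjecture 1.1]). The "only if" direction is known [Ach, Zy1]. The converse was known for special classes of $A$ [MP, Cha, Ach, Tha].

Zywina proved the general case *assuming the Mumford–Tate conjecture*. Under that assumption he also identified the Galois groups of Frobenius polynomials [Zy1, Zy3]. Under the same assumption, Costa, Lombardo and Voight [CLV] recovered the centre of $\mathrm{End}(A)\otimes\mathbb Q$ from two Frobenius fields.

The Mumford–Tate conjecture also predicts that the $G_\ell$ have a common form over $\mathbb Q$. Building on Larsen–Pink [LP2], Pink [Pin, Theorem 5.13] proved this for a density one set of $\ell$ when $\mathrm{End}(A)=\mathbb Z$. Hui [Hui] treated certain groups of type A. See [HY, §1.2] for the present state of this question.

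### New results

The following results assume no conjecture and make no further hypothesis on $A$.

**Theorem 1.** *Write $A\sim\prod A_s^{n_s}$ with the $A_s$ simple and pairwise non-isogenous. Let $m_s^2$ be the dimension of $\mathrm{End}(A_s)\otimes\mathbb Q$ over its centre. For almost all $v$ we have $A_{s,v}\sim B_s^{m_s}$, where the $B_s$ are absolutely simple and pairwise geometrically non-isogenous. In particular, the Murty–Patankar conjecture is true.*

**Theorem 2.** *There is a quasi-split connected reductive group $G/\mathbb Q$, with Weyl group $W$ and splitting field $k$, having the following properties.*

1. *$G_\ell\cong G_{\mathbb Q_\ell}$ for all $\ell$ in a set of primes of density one. Under these isomorphisms the weights of $V_\ell A$ and their multiplicities are independent of $\ell$.*
2. *For every number field $L\supseteq k$ and almost all $v$, we have $N_v\cap L=k$ and $\mathrm{Gal}(N_v/k)\cong W$.*

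In particular, the dimensions of the spaces of Tate classes on all powers of $A$ are independent of $\ell$ on a single set of primes of density one.

**Corollary 3.** *Suppose $A$ is isogenous to a power of a simple abelian variety, and let $E$ be the centre of $\mathrm{End}(A)\otimes\mathbb Q$. Fix a number field $F$. For almost all $v$, the Frobenius endomorphism generates a field $\mathbb Q(\pi_v)$ containing a copy of $E$, and every field that embeds in both $F$ and $\mathbb Q(\pi_v)$ embeds in $E$.*

Taking $F$ to be another Frobenius field makes [CLV, Theorem 1.1] unconditional. Theorem 2 does the same for [CLV, Theorem 1.2], with $G$ in place of the Mumford–Tate group. We do not prove the Mumford–Tate conjecture itself.

### Method

Sieving modulo primes $\ell$, as in [Cha, Zy1], produces elements of $\mathrm{Gal}(N_v/\mathbb Q)$. Without the Mumford–Tate conjecture, these are known only up to symmetries that permute the simple factors of $G_\ell$. This is a real obstacle. For $\mathrm{SL}_2^n$ one obtains a subgroup of $(\mathbb Z/2)^n$ containing a vector of every Hamming weight, and such a subgroup can be proper.

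We label the factors by a reciprocity law. Each simple factor has a spinor norm, which gives a character of $\mathrm{Gal}_K$. Hodge–Tate theory shows that factors which could be confused give characters ramified at disjoint sets of places above $\ell$. Class field theory transfers these labels to a Kummer extension of $N_v$ (§4). An integrality argument (§3) and a result on signed permutation groups (§6) show that no label is trivial.

The integrality argument adapts the one used for ordinary reduction by Ogus [Og] and Pink [Pin, §7]. The use of short roots comes from [LP1], and §5 adapts a method of [LP2].

## 2. Weights and roots

### 2.1. Known results used

Let $E$ be the centre of $\mathrm{End}(A)\otimes\mathbb Q$ and let $\Sigma=\mathrm{Hom}(E,\overline{\mathbb Q})$. The letter $\lambda$ denotes an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$, and $\mathrm{Frob}_\lambda\in\mathrm{Gal}_{\mathbb Q}$ is an associated Frobenius element.

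**(F1)** [Fal], [Pin, Corollary 5.11]. The group $G_\ell$ is reductive, with simple factors of classical type. For $\sigma\in\Sigma$, the $\lambda\sigma$-eigenspace of $E$ in $V_\ell A\otimes\overline{\mathbb Q}_\ell$ is a multiple of an irreducible representation $U_\sigma$, with multiplicity independent of $\lambda$. The $U_\sigma$ are pairwise non-isomorphic and minuscule. Thus the weights of $U_\sigma$ form one Weyl orbit and have multiplicity one.

**(F2)** (Serre; see [LP3], [Zy1, §2].) The rank $r$ of $G_\ell$ is independent of $\ell$. For almost all $v$, the Frobenius eigenvalues generate a free abelian group $X_v\subset\overline{\mathbb Q}^\times$ of rank $r$. A proper closed conjugation-invariant subvariety of $G_\ell$ contains $\rho_\ell(\mathrm{Frob}_v)$ only for a set of $v$ of density zero.

**(F3)** [Win], [Zy2, Theorem 1.2]. For large $\ell$, the closure of $G_\ell$ in $\mathrm{GL}(T_\ell A)$ is reductive over $\mathbb Z_\ell$. Let $\bar G_\ell$ be its special fibre. Let $S_\ell\subset \bar G_\ell(\mathbb F_\ell)$ be the commutator subgroup, which is perfect and is the image of $\bar G_\ell^{\rm sc}(\mathbb F_\ell)$. For each finite extension $K'/K$ and all large $\ell$, the mod $\ell$ image $\bar\rho_\ell(\mathrm{Gal}_{K'})$ contains $S_\ell$.

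**(F4)** [Se, Théorème 1]. Consider a family, indexed by primes $\ell$, of $\ell$-adic or mod $\ell$ Galois representations of a number field, of bounded dimension. Suppose that, after a finite extension, each is unramified outside $\ell$ and a fixed finite set, with pro-$\ell$ inertia at the places not above $\ell$. Then, after a finite extension, the image of their product is the product of their images. The $\rho_\ell$ satisfy these hypotheses.

### 2.2. The common weight lattice

Call $v$ *good* if it is a place of good reduction, its norm is a prime $p$, and $X_v$ is free of rank $r$. Almost all $v$ are good, and we consider only these.

Let $\Omega_{v,\sigma}$ be the set of images of $\pi_v$ under the homomorphisms $E[\pi_v]\to\overline{\mathbb Q}$ extending $\sigma$. For $\ell\ne p$, the element $\rho_\ell(\mathrm{Frob}_v)$ generates a Zariski dense subgroup of a maximal torus of $G_\ell$. Evaluation at this element identifies the character group of the torus with $\lambda(X_v)$, and the weights of $U_\sigma$ with $\lambda(\Omega_{v,\sigma})$.

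Maximal tori are conjugate, so the structure $(X_v,(\Omega_{v,\sigma})_\sigma)$ is independent of $v$ up to isomorphism. Fix a model $(X,(\Omega_\sigma)_\sigma)$. The sets $\Omega_\sigma$ generate $X$, and by (F1) they are disjoint.

Let $\Gamma^+$ be the finite group of automorphisms of $X$ that permute the sets $\Omega_\sigma$. Let $\Gamma$ be the subgroup preserving each of them. For each $v$ choose a *marking*, that is, an isomorphism $t_v:X\to X_v$ with $t_v(\Omega_\sigma)=\Omega_{v,\sigma}$. Define
$$\varphi_v:\mathrm{Gal}_{\mathbb Q}\to\Gamma^+,\qquad g(t_v(x))=t_v(\varphi_v(g)x).$$
Its kernel is $\mathrm{Gal}_{N_v}$, and $\varphi_v(g)\Omega_\sigma=\Omega_{g\sigma}$. In particular $N_v$ contains every $\sigma(E)$. Changing the marking conjugates $\varphi_v$ by $\Gamma$.

For each $\lambda$, identify $X$ with the character group of a maximal torus of $G_\ell$ so that $\Omega_\sigma$ is the set of weights of $U_\sigma$. This gives a root system $R_\lambda\subset X$ with Weyl group $W_\lambda\subset\Gamma$. For large $\ell$ the group $G_\ell$ is unramified, by (F3). It is then determined by its root datum and its Frobenius coset $W_\lambda F_\lambda\subset\Gamma^+$.

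### 2.3. Short roots

We regard $A_1$ as $B_1$ and $C_2$ as $B_2$. All roots of a simply laced factor count as short.

The convex hull of the weights of a nontrivial minuscule representation of a simple classical group is a hypersimplex, cube, cross-polytope or half-cube. In each case its edge vectors are exactly the short roots. The hull of $\Omega_\sigma$ is a product of such polytopes. Therefore the set $R^0$ of edge vectors of all these hulls is the set of short roots of $R_\lambda$, *for every* $\lambda$.

Let $W^0$ be the Weyl group of $R^0$. It is normal in $\Gamma^+$. Let $I$ be the set of irreducible components of $R^0$, and let $X_i\subset X_{\mathbb Q}$ be the span of the component $i$. A simple factor $j$ of $R_\lambda$ contains a set $I_j$ of components:

- in type $B_n$, it contains $n$ components $\{\pm\alpha_i\}$ of rank one;
- in type $C_n$ with $n\ge3$, it contains one component, of type $D_n$;
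- in the remaining types, the factor is itself a component.

We have
$$\Omega_\sigma=c_\sigma+\sum_{i\in I}\Omega_{\sigma,i},\tag{1}$$
where $c_\sigma$ is the barycentre and $\Omega_{\sigma,i}\subset X_i$ is either $\{0\}$ or a minuscule orbit.

Let $\Gamma_i$ be the group of automorphisms of $X_i$ preserving every $\Omega_{\sigma,i}$. By (1), $\Gamma$ is the product, over its orbits $O\subset I$, of the wreath products $\Gamma_i\wr\mathrm{Sym}(O)$, where $i\in O$. The Weyl group of $i$ has index at most two in $\Gamma_i$, because the quotient acts faithfully on the Dynkin diagram and fixes a minuscule node.

Call $W\subset\Gamma$ *admissible* if it is the Weyl group of a classical root system $R\subset X$ whose short roots are $R^0$. Then $W$ determines $R$: the long roots are the nonzero vectors $\alpha-s\alpha$, with $\alpha\in R^0$ and $s\in W\setminus W^0$ a reflection.

The group $\Gamma/W^0$ acts faithfully on the nodes of the Dynkin diagram of $R^0$. In this action $W/W^0$ is a *Young subgroup*, meaning the full product of the symmetric groups of its orbits. A factor $B_n$ contributes $\mathfrak S_n$, and a factor $C_n$ contributes $\mathfrak S_2$.

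**Lemma 4.** *Let $W_1,W_2$ be admissible and normalised by $F_1,F_2\in\Gamma^+$ respectively. If $W_1F_1$ and $W_2F_2$ meet the same $\Gamma$-conjugacy classes, then these cosets are $\Gamma$-conjugate.*

*Proof.* Work modulo $W^0$, inside the coset $\Gamma F_1=\Gamma F_2$. By the usual description of conjugacy in wreath products, the class of an element is given by its cycles on $I$. Each cycle is recorded with the set of $\Gamma$-orbits it visits, its length, and its first-return diagram automorphism. Given the first two data, the third takes at most two values; call it the parity.

In a coset $WF$, the $F$-orbits of simple factors contribute independently, as follows.

- An orbit of type $C$ gives one cycle, of arbitrary parity.
- An orbit of type $A$ or $D$ gives one cycle, of fixed parity.
- An orbit of $b$ factors $B_a$ gives cycles of lengths $ba_1,\dots,ba_s$, for an arbitrary partition $a=\sum a_u$.

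We claim that the set of classes determines the number of orbits of each kind. For the first two kinds, consider the least number of cycles with given data that an element of the coset can have.

For type $B$, fix the set of $\Gamma$-orbits visited. An element with fewest cycles gives the multiset of the products $ab$. For a real function $f$ on lengths, the maximum over the coset of $\sum_{\text{cycles}}f(\text{length})$ is a sum of terms $h_{a,b}(f)$, one for each pair $(a,b)$. Suppose the two multisets of pairs differ. Cancel their common pairs and let $n$ be the largest remaining product. Put $f(x)=x^2$ for $x<n$ and $f(n)=t$. For $ab<n$, the term $h_{a,b}$ does not depend on $t$. For $ab=n$ it equals $t$ if $a=1$, and $\max(t,\,b^2+(n-b)^2)$ if $a\ge2$. The changes of slope in $t$ determine the pairs with $ab=n$. This contradicts the cancellation and proves the claim.

Now choose $g_1\in W_1F_1$ and $g_2\in W_2F_2$ in which each orbit of type $B$ gives a single cycle and the cycles of type $C$ have matching parities. Some element of $\Gamma$ conjugates $g_1$ to $g_2$ while matching cycles of the same kind. The factors in a cycle of kind $(a,b)$ are the orbits of the $b$-th power of the cycle. So this element also carries $W_1$ to $W_2$. ∎

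## 3. A Kummer extension of the Frobenius field

For each $\Gamma$-orbit $O\subset I$, choose $\sigma(O)$ such that $\Omega_i:=\Omega_{\sigma(O),i}\neq\{0\}$ for $i\in O$. Put
$$d_i=|\Omega_i|,\qquad \tau_i=\sum_{\omega\in\Omega_i}[\omega]\in\mathbb Z[X_{\mathbb Q}],\qquad b_i=\tau_i^{d_i}.$$
The elements of $\Omega_i$ are nonzero, sum to zero, and are congruent modulo the root lattice. Hence $b_i$ lies in the group ring of the root lattice. The group $\Gamma$ permutes the $b_i$. In rank one, $d_i=2$ and $b_i=[\alpha_i]+2+[-\alpha_i]$. Let $e$ be the least common multiple of the $d_i$.

We use the following consequence of (F2):

> **(Z)** If $0\ne f\in\overline{\mathbb Q}[X]$, then $f(t_v)\neq0$ for almost all $v$.

Indeed, the product of the $\Gamma$-conjugates of $f$ defines a nonzero class function on $G_\ell$. We add to the definition of "good" the condition that every $b_i(t_v)$ is nonzero.

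Fix a finite Galois extension $L_0/\mathbb Q$ containing $\mu_e$, one field $N_{v_0}$, and all conjugates of $K$ together with the $e$-th roots of their units. **In §§3–7, $L$ denotes a finite Galois extension of $\mathbb Q$ containing $L_0$.**

Put $Z=\prod_i\mu_{d_i}$. Choose $y_i\in\overline{\mathbb Q}$ with $y_i^{d_i}=b_i(t_v)$. We obtain a homomorphism
$$\mathrm{Gal}_{L_0}\to Z\rtimes\Gamma,\qquad g\mapsto(z,w),\qquad w=\varphi_v(g),\quad g(y_i)=z_{wi}\,y_{wi}.\tag{2}$$
Its conjugacy class does not depend on the choices. For $S\subset I$, the formula $\psi_S(z,w)=\prod_{i\in S}z_i$ defines a character of the stabiliser of $S$.

**Proposition 5.** *Fix $L$. For almost all $v$, the image of $\mathrm{Gal}_L$ under (2) has the following property for every $\Gamma$-orbit $O$.*

> **(T)** *For every nonempty $S\subset O$, the character $\psi_S$ is nontrivial on the stabiliser of $S$.*

*Proof.* Extend $t_v$ to a homomorphism $t:X_{\mathbb Q}\to\overline{\mathbb Q}^\times$. Put $\Omega_S=\sum_{i\in S}\Omega_i$ and $\tau_S=\prod_{i\in S}\tau_i$. Then $y=\prod_{i\in S}y_i$ equals $\tau_S(t)=\sum_{\omega\in\Omega_S}t(\omega)$ up to an element of $\mu_e$.

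The set $\Omega_S$ has mean zero, and by (1) a translate of it lies in $\Omega_{\sigma(O)}$. By the Weil bounds, each $t(\omega)$ with $\omega\in\Omega_S$ therefore has absolute value one at every place not above $p$, including the infinite places.

Take a valuation above $p$, normalised so that $p$ has valuation one. Frobenius eigenvalues have valuations in $[0,1]$. So the valuations of the $t(\omega)$ lie in an interval of length one and have mean zero. Hence they are all *strictly greater than $-1$*.

Suppose $\psi_S$ is trivial on the stabiliser of $S$. Then $y$ lies in the fixed field $L_S$ of that stabiliser. We may assume that $p$ is unramified in $L$. The element $c=\mathrm{Tr}_{L_S/L}(y)$ has integer valuations greater than $-1$ above $p$, so it is an algebraic integer. Its conjugates are bounded independently of $v$. Thus $c$ lies in a finite set independent of $v$.

It follows that $t$ is a zero of one of finitely many expressions
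$$\sum_{S'}\zeta_{S'}\tau_{S'}-c,$$
where $\zeta_{S'}\in\mu_e$ and $S'$ runs over the Galois orbit of $S$. Each expression is nonzero, because the sets $\Omega_{S'}$ are disjoint and do not contain $0$. Take norms from $\overline{\mathbb Q}[\frac1eX]$ to $\overline{\mathbb Q}[X]$ and apply (Z). ∎

## 4. Frobenius elements above ℓ

From now on $\ell$ is sufficiently large. Let $\Lambda(L)$ be the set of $\lambda$ with $\lambda(L)\subset\mathbb Q_\ell$. For $\lambda\in\Lambda(L_0)$, the Frobenius torus at $v_0$ is split, so $G_\ell$ and $\bar G_\ell$ are split. We then use $\lambda$ to view $\mu_e$ inside $\mathbb F_\ell^\times$.

### 4.1. Generic elements and spinor norms

For $\gamma\in W_\lambda F_\lambda$, the group $\bar G_\ell$ has a maximal torus $T_\gamma$ with
$$T_\gamma(\mathbb F_\ell)=\{t\in\mathrm{Hom}(X,\overline{\mathbb F}_\ell^\times):t(x)^\ell=t(\gamma x)\}.$$
Call $t$ *generic* if it is injective on each $\Omega_\sigma$ and all $b_i(t)\ne0$. A generic $t$ has trivial stabiliser in $\Gamma$, so its centraliser is $T_\gamma$.

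Suppose that $\bar\rho_\ell(\mathrm{Frob}_v)$ is conjugate to a generic $t\in T_\gamma(\mathbb F_\ell)$. Class functions commute with reduction, so for a suitable marking $\lambda\circ t_v$ reduces to $t$. By genericity,
$$\ell\text{ is unramified in }N_v\quad\text{and}\quad\varphi_v(\mathrm{Frob}_\lambda)=\gamma.\tag{3}$$
For fixed $v$, the supposition holds for some $\gamma$ and $t$ once $\ell$ is large, since the reduction of $\lambda\circ t_v$ is then generic.

Now let $\lambda\in\Lambda(L_0)$, and let $t\in T_w(\mathbb F_\ell)$ be generic. Choose $d_i$-th roots $\bar y_i$ of $b_i(t)$, and define $z(t)\in Z$ by $\bar y_i^{\,\ell}=z(t)_{wi}\,\bar y_{wi}$. In the situation of (3), the image of $\mathrm{Frob}_\lambda$ under (2) is conjugate to $(z(t),w)$.

Let $j$ be a simple factor of $R_\lambda$, with $I_j\subset O$, and write $d=d_i$ for $i\in O$. The tensor factor $U_j$ of $U_{\sigma(O)}$ belonging to $j$ has character $\prod_{i\in I_j}\tau_i$. We write $U_j$ also for the corresponding minuscule representation in characteristic $\ell$.

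Given $g\in\bar G_\ell(\mathbb F_\ell)$, lift its image in the adjoint group of the factor $j$ to an $\overline{\mathbb F}_\ell$-point $\tilde g$ of the simply connected cover. Frobenius multiplies $\tilde g$ by a central element, which acts on $U_j$ by a scalar $\varepsilon_j(g)\in\mu_d$. This defines a character $\varepsilon_j$ of $\bar G_\ell(\mathbb F_\ell)/S_\ell$. In type $B$ it is the spinor norm.

For generic $t$, the trace of $\tilde t$ on $U_j$ has $d$-th power $\prod_{i\in I_j}b_i(t)\neq0$. So it equals $\prod_{i\in I_j}\bar y_i$ up to $\mu_d$. Applying Frobenius gives
$$\varepsilon_j(t)=\prod_{i\in I_j}z(t)_i.\tag{4}$$

**Lemma 6.** *There is $c>0$, independent of $\lambda$, with the following properties. Let $\mathcal C$ be a coset of $S_\ell$ in $\bar G_\ell(\mathbb F_\ell)$.*

*(a) For $\gamma\in W_\lambda F_\lambda$, at least $c|\mathcal C|$ elements of $\mathcal C$ are conjugate to generic elements $t\in T_\gamma(\mathbb F_\ell)$.*

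*(b) Let $\lambda\in\Lambda(L_0)$ and $(z,w)\in Z\rtimes W_\lambda$, with $\prod_{i\in I_j}z_i=\varepsilon_j(\mathcal C)$ for all $j$. Then (a) holds for $\gamma=w$ even if we require $(z(t),w)$ to be $Z$-conjugate to $(z,w)$.*

*Proof.* (a) Let $r'$ be the semisimple rank. By [DL, Proposition 1.23], the set $\mathcal C\cap T_\gamma(\mathbb F_\ell)$ is a coset of the image of $T_\gamma^{\rm sc}(\mathbb F_\ell)$. It has
$$|\mathcal C|\,|T_\gamma(\mathbb F_\ell)|/|\bar G_\ell(\mathbb F_\ell)|\gg\ell^{r'}$$
elements. The non-generic ones are zeros of a fixed nonzero element of the group ring of the root lattice, so there are $O(\ell^{r'-1})$ of them. A generic element has $|\bar G_\ell(\mathbb F_\ell)|/|T_\gamma(\mathbb F_\ell)|$ conjugates. All of them lie in $\mathcal C$, and at most $|W_\lambda|$ lie in $T_\gamma$. This proves (a).

(b) The $Z$-class of $(z,w)$ is determined by the products of the $z_i$ over the cycles $C$ of $w$ on $I$. By (4), only factors of type $B$ need attention.

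For such a factor, the group of $\mathbb F_\ell$-points of the adjoint torus is a product, over the cycles $C\subset I_j$, of cyclic groups of order $\ell^{|C|}\mp1$. The coordinate belonging to $C$ is $x=t(\alpha_i)$, for one $i\in C$. Since $\bar y_i=\sqrt x+1/\sqrt x$,
$$\prod_{i\in C}z(t)_i=x^{(\ell^{|C|}\mp1)/2}.$$
This is the quadratic character of that cyclic group.

The image of the simply connected torus has index two, and the product of these quadratic characters is trivial on it. So the image is the kernel of that product. Hence all systems of signs with product $\varepsilon_j(\mathcal C)$ occur equally often on $\mathcal C\cap T_w(\mathbb F_\ell)$, independently for different $j$. The count in (a) loses a factor of at most $2^{|I|}$. ∎

### 4.2. Reciprocity

Let $\mathfrak m$ be a modulus of $K$ containing the real places and the places of bad reduction. Take it so large that every $x\equiv1\pmod{\mathfrak m}$ is an $e$-th power locally at each place of $\mathfrak m$.

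Fix a ray class $\mathfrak c$ modulo $\mathfrak m$ and an ideal $\mathfrak a\in\mathfrak c$. For $v\in\mathfrak c$, write $v=\mathfrak a\cdot(x_v)$ with $x_v\equiv1\pmod{\mathfrak m}$. Let $M=\prod_\kappa\mu_e$, where $\kappa$ runs over the embeddings $K\to L_0$. The Kummer characters of the numbers $\kappa(x_v)$, together with (2), define
$$\tilde\varphi_v:\mathrm{Gal}_{L_0}\to\widetilde\Gamma:=(Z\rtimes\Gamma)\times M.$$

For $\lambda\in\Lambda(L_0)$, the $M$-coordinate of $\tilde\varphi_v(\mathrm{Frob}_\lambda)$ is $\vartheta_\lambda(x_v)$, where
$$\vartheta_\lambda:(\mathcal O_K/\ell)^\times\twoheadrightarrow M,\qquad x\mapsto\big(\lambda\kappa(x)^{(\ell-1)/e}\big)_\kappa.$$
The *support* of a character of $M$ is the set of coordinates on which it is nontrivial.

**Lemma 7.** *Let $\lambda\in\Lambda(L_0)$. For each simple factor $j$ there are a constant $\eta_j$ and a character $\chi_j$ of $M$, with values in the same group $\mu_d$ as $\varepsilon_j$, such that*
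$$\varepsilon_j(\bar\rho_\ell(\mathrm{Frob}_v))=\eta_j\,\chi_j(\vartheta_\lambda(x_v))\qquad(v\in\mathfrak c,\ v\nmid\ell).$$
*For each $\Gamma$-orbit $O$, the characters $\chi_j$ with $I_j\subset O$ have pairwise disjoint supports.*

*Proof.* The character $\varepsilon_j\circ\bar\rho_\ell$ has order dividing $e$ and is unramified outside $\mathfrak m\ell$. The places above $\ell$ correspond to the embeddings $\lambda\kappa$. On the units at such a place, the associated idele class character is a power of the $e$-th power residue symbol. Artin reciprocity applied to $x_v$ gives the formula, with $\eta_j$ the value of the character at $\mathfrak a$. The support of $\chi_j$ corresponds to the places above $\ell$ where $\varepsilon_j\circ\bar\rho_\ell$ ramifies.

Let $\mathfrak l\mid\ell$. At $\mathfrak l$, the representation $V_\ell A$ is crystalline with Hodge–Tate weights $0$ and $1$. Hence every algebraic representation of $G_\ell$ gives a crystalline representation, whose weights are those of the Hodge–Tate cocharacter $\mu$ of $G_\ell$.

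On $U_{\sigma(O)}$, the weights of $\mu$ differ by at most one. So $\mu$ is non-scalar on at most one tensor factor of $U_{\sigma(O)}$. For every other $j$ with $I_j\subset O$, the Lie algebra of the factor $j$ is crystalline with all weights zero, and is therefore unramified at $\mathfrak l$. The homomorphism to the adjoint group of this factor is then unramified at $\mathfrak l$, and so is $\varepsilon_j\circ\bar\rho_\ell$. ∎

Call $(R_\lambda,(\chi_j),(\eta_j))$ the *type* of $\lambda$. There are finitely many types. Attach to each the set
$$\widetilde W_\lambda=\Big\{(z,w,m)\in\widetilde\Gamma:\ w\in W_\lambda,\ \prod_{i\in I_j}z_i=\eta_j\chi_j(m)\text{ for all }j\Big\}.$$
By (3), (4) and Lemma 7:

> **(U)** For fixed $v\in\mathfrak c$ and all $\lambda\in\Lambda(L_0)$ with $\ell$ large, the element $\tilde\varphi_v(\mathrm{Frob}_\lambda)$ is $\widetilde\Gamma$-conjugate into $\widetilde W_\lambda$.

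### 4.3. The sieve

**Proposition 8.** *Let $\Lambda$ be a set of embeddings $\lambda$ involving infinitely many primes $\ell$.*

*(a) Suppose $\gamma\in W_\lambda F_\lambda$ for all $\lambda\in\Lambda$. For almost all $v$ there is $\lambda\in\Lambda$, unramified in $N_v$, with $\varphi_v(\mathrm{Frob}_\lambda)$ $\Gamma$-conjugate to $\gamma$.*

*(b) Suppose $\Lambda\subset\Lambda(L_0)$ and $(z,w,m)\in\widetilde W_\lambda$ for all $\lambda\in\Lambda$. For almost all $v\in\mathfrak c$ there is $\lambda\in\Lambda$ with $\tilde\varphi_v(\mathrm{Frob}_\lambda)$ conjugate to $(z,w,m)$.*

*Proof.* We prove (b). Part (a) is the same argument with $M$ and $\mathfrak c$ omitted. Keep one $\lambda$ for each $\ell$.

By the choice of $L_0$, the map $\vartheta_\lambda$ kills $\mathcal O_K^\times$. By class field theory it defines a homomorphism from the Galois group of the Hilbert class field of $K$ to $M$. This homomorphism is unramified outside $\ell$, and the inertia groups above $\ell$ generate $M$. The element $\vartheta_\lambda(x_v)$ is its value on $\mathrm{Frob}_v$ divided by the Artin symbol of $\mathfrak a$.

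Apply (F4) to the pairs $(\bar\rho_\ell,\vartheta_\lambda)$. After discarding finitely many $\ell$, we find a finite extension $K'$ of the ray class field modulo $\mathfrak m$ over which these pairs are independent. For large $\ell$, the image $H_\ell$ of $\mathrm{Gal}_{K'}$ surjects onto $M$. It also contains $S_\ell\times1$, by (F3) and because $S_\ell$ is perfect.

Fix a coset of $\mathrm{Gal}_{K'}$ in $\mathrm{Gal}_K$ lying over $\mathfrak c$, with its Haar probability measure. The functions on this coset that give $(\bar\rho_\ell(\mathrm{Frob}_v),\vartheta_\lambda(x_v))$ are independent for different $\ell$. Each is uniformly distributed on a coset of $H_\ell$. The second coordinate equals $m$ with probability $1/|M|$. Given this, the first is uniform on a union of cosets of $S_\ell$, and by Lemma 7 we have $\varepsilon_j=\eta_j\chi_j(m)$ on all of them.

By Lemma 6(b), each $\ell$ therefore produces the required class with probability at least $c/|M|$. By Chebotarev's theorem, the set of $v$ for which $s$ given primes all fail has upper density at most $(1-c/|M|)^s$. Let $s\to\infty$. ∎

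## 5. A single type accounts for all classes

**Proposition 9.** *There are a field $L_1$ and a type, with associated set $\widetilde W$, such that the following holds for every $L\supseteq L_1$. The type occurs in $\Lambda(L)$ for infinitely many $\ell$. For almost all $v\in\mathfrak c$, the group $\tilde\varphi_v(\mathrm{Gal}_L)$ meets exactly the same conjugacy classes of $\widetilde\Gamma$ as $\widetilde W$.*

*Proof.* Let $\mathcal T(L)$ be the set of types occurring in $\Lambda(L)$ for infinitely many $\ell$. Let $o(L)$ be the largest integer $o$ such that $|\tilde\varphi_v(\mathrm{Gal}_L)|\ge o$ on a set of $v\in\mathfrak c$ of positive upper density. Both can only decrease as $L$ grows. Choose $L_1$ beyond which they are constant, equal to $\mathcal T$ and $o$.

Let $C_1,\dots,C_s$ be the conjugacy classes that meet the set attached to some type in $\mathcal T$. Let $L\supseteq L_1$. By (U) and Chebotarev's theorem, $\tilde\varphi_v(\mathrm{Gal}_L)\subset\bigcup C_u$ for every $v\in\mathfrak c$. By Proposition 8(b), this group meets every $C_u$ for almost all $v\in\mathfrak c$. It remains to find one type in $\mathcal T$ whose set meets every $C_u$.

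By the definition of $o$, we have $\tilde\varphi_v(\mathrm{Gal}_L)=\tilde\varphi_v(\mathrm{Gal}_{L_1})$ on a set of positive upper density. So we can choose $v_1,L_2,v_2,\dots,L_s,v_s$ in turn such that:

- $\tilde\varphi_{v_u}(\mathrm{Gal}_{L_u})=\tilde\varphi_{v_u}(\mathrm{Gal}_{L_1})$, and this group meets $C_u$;
- $L_{u+1}\supseteq L_u$, and $\tilde\varphi_{v_u}$ is trivial on $\mathrm{Gal}_{L_{u+1}}$.

Then $\mathrm{Gal}_{L_1}$ surjects onto the product of its images under the $\tilde\varphi_{v_u}$. Hence for infinitely many $\ell$ there is $\lambda\in\Lambda(L_1)$ with $\tilde\varphi_{v_u}(\mathrm{Frob}_\lambda)\in C_u$ for all $u$. Some type occurs among these $\lambda$ for infinitely many $\ell$. It belongs to $\mathcal T$, and by (U) its set meets every $C_u$. ∎

The set $\widetilde W$ meets the class of the identity. So for this type **all $\eta_j$ equal $1$**.

## 6. Signed permutation groups

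This section is pure group theory. It is needed for the factors of type $B$, since the weights do not show how the rank one components are grouped into factors.

For a finite set $O$, let $\mathfrak B(O)=\{\pm1\}^O\rtimes\mathrm{Sym}(O)$. Define $\psi_S$ and property (T) as in §3. The *cycles* of an element are those of its underlying permutation, including fixed points. A cycle $C$ is *positive* or *negative* according to the value of $\psi_C$. Conjugacy classes are determined by the lengths and signs of the cycles.

Call an element *positive* if all its cycles are positive. Such elements are the conjugates of unsigned permutations, so their powers are positive.

We use two classical theorems about a primitive permutation group of degree $D$.

- (Marggraff; [LT], [Wie, 13.8].) If it contains a cycle of length $a$ with $1<a<D$, it is $(D-a+1)$-transitive.
- (Jordan; [Wie, 13.9].) If it contains a cycle of prime length at most $D-3$, it contains the alternating group.

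We also use three facts about primes. They follow from Nagura's theorem [Nag], that $(x,6x/5)$ contains a prime for $x\ge25$, and inspection of small cases.

- For $a\ge2$, there is a prime in $[2a,3a]$.
- For $n\ge8$, there is a prime in $(n/2,n-3]$.
- For $n\ge11$, there are two primes in $(n/2,n]$.

**Lemma 10.** *Let $\Delta\subset\mathfrak B(O)$ be a subgroup and let $n\ge1$. Assume the following.*

*(i) Every cycle of every element has length at most $n$, and every cycle of length $n$ is positive.*

*(ii) Some positive $u\in\Delta$ has a cycle $B$ of length $n$ and fixes all other points.*

*(iii) For each $c\ge2$ with $n/2<c\le n$, some positive $\theta_c\in\Delta$ moves a point of $B$ and has only cycles of lengths $c$ and $1$.*

*Then $\Delta$ does not satisfy (T).*

*Proof.* For $n=1$, take $S=B$. Suppose $n\ge2$ and that (T) holds.

If $\delta$ fixes a translate $B'$ of $B$ pointwise, multiply it by the corresponding conjugate of $u$. Then (i) gives
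$$\psi_{B'}(\delta)=1.\tag{5}$$
So $\psi_B$ is a nontrivial character of the permutation group $H_B$ induced on $B$ by its stabiliser.

Let $P$ be the smallest block of imprimitivity containing $B$ in the $\Delta$-orbit containing $B$. Let $\Delta_P$ be its stabiliser. Partition $P$ into a system of maximal proper blocks, which we call *cells*. Say there are $D$ cells, each of size $b$. The group $\Delta_P$ acts primitively on the cells.

By minimality of $P$, no cell contains $B$. A cell meeting both $B$ and its complement would be $u$-stable and hence would contain $B$. So $B$ is a union of $a=n/b\ge2$ cells, which $u$ permutes cyclically. If $a<D$, Marggraff's theorem shows that $\Delta_P$ is 2-transitive on the cells and that every union of $a$ cells is a translate of $B$.

For a prime $q\in(n/2,n]$, the element $\theta_q$ stabilises $P$. Otherwise $\theta_qu$ would have a cycle of length $qn$.

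**Case 1: $b=1$ and $P=B$.** For $n\ge3$, we claim that $\theta_{n-1}$ also stabilises $B$. Suppose instead that $B$ has $f\ge2$ translates under it. Then all cycles of $\theta_{n-1}^f$ on $B$ have length $(n-1)/f$. This length divides $n$, so it is $1$. Then $\theta_{n-1}u$ has a cycle of length $fn$, contrary to (i).

Let $N=\ker\psi_B$, a subgroup of index two in $H_B$. It contains an $n$-cycle, an $(n-1)$-cycle, and a $q$-cycle for each prime $q\in(n/2,n]$. So it is 2-transitive and contains an odd permutation. For $n\ge8$, Jordan's theorem gives $N=\mathfrak S_n$. For $n\le7$, the only other possibilities are $\mathrm{AGL}_1(5)$, $\mathrm{PGL}_2(5)$ and $\mathrm{AGL}_1(7)$. All these groups are self-normalising in $\mathfrak S_n$, a contradiction.

**Case 2: $b=1$ and $P\ne B$.** The group $\Delta_P$ acts on the cube $\{\pm1\}^P$ by signed permutations. It permutes the monomials $\prod_{i\in S}x_i$ up to sign, and the stabiliser of $S$ acts on this monomial by $\psi_S$. By (T), every invariant function on the cube is constant. So the action is transitive, and $2^D$ divides the order of the image of $\Delta_P$ in $\mathfrak B(P)$.

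Equation (5) applies to every $n$-subset of $P$, and $n<D$. So an element fixing $P$ pointwise has constant sign on $P$. Hence $2^{D-1}$ divides the order of the image of $\Delta_P$ in $\mathrm{Sym}(P)$. The 2-adic valuation of $D!$ is at most $D-1$, with equality only when $D$ is a power of $2$. So $D$ is a power of $2$, and the image contains a Sylow 2-subgroup of $\mathrm{Sym}(P)$. It therefore contains a $D$-cycle, contrary to (i).

**Case 3: $b\ge2$.** Let $q\in(n/2,n]$ be any prime. Since $b<q$, the element $\theta_q$ has a $q$-cycle on the cells. So $D\ge q>a$. The element $h=u^a$ acts as a $b$-cycle on each cell of $B$ and fixes the other points.

We claim that some $\xi\in\Delta_P$ stabilises every cell and moves points in exactly two cells. If $b=2$, multiply two conjugates of $h$ whose supports share $a-1$ cells. If $b\ge3$, we can choose $q\ge2a$, so $D\ge2a$. Then some conjugate $u'$ of $u$ has support meeting $B$ in exactly one cell, and we take $\xi=h^{-1}u'hu'^{-1}$. This proves the claim. By 2-transitivity the two cells can be prescribed.

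Suppose $\delta\in\Delta_P$ has a cycle of length $c<D$ on the cells. Choose $\xi$ moving points in exactly one cell of this cycle. On that cell $\delta^c$ and $(\delta\xi)^c$ differ, so one of them is nontrivial. By (i),
$$2c\le n.\tag{6}$$
Applied to $\theta_q$, this shows that $q=D$ for every prime $q\in(n/2,n]$. Since $n$ is composite, $(n,D)$ is $(4,3)$, $(6,5)$ or $(10,7)$.

Suppose $b=2$ and $a$ is odd. Then $\theta_qh$ is an odd permutation of $P$ that permutes all the cells cyclically. So it is a $2q$-cycle on $P$, contrary to (i).

Otherwise $a=2$. Then $\Delta_P$ induces the full symmetric group on the cells, and (6) gives $2(D-1)\le n$. This leaves only $n=4$ and $D=3$. Now $H_B$ lies in the dihedral group of order $8$ preserving the two cells of $B$. That group is generated by the restrictions of $u$ and of a conjugate of $h$ whose support meets $B$ in one cell. Both elements are positive. So $\psi_B$ is trivial, a contradiction. ∎

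**Proposition 11.** *Let $O=\bigsqcup_{j\in J}I_j$ be a partition and let $J_1\subset J$. Let $\mathcal W\subset\mathfrak B(O)\times\{\pm1\}^J$ consist of the pairs $(\delta,m)$ such that $\delta$ stabilises every $I_j$, $\psi_{I_j}(\delta)=m_j$ for all $j$, and $m_j=1$ for $j\notin J_1$.*

*Let $\Delta\subset\mathfrak B(O)\times\{\pm1\}^J$ be a subgroup that meets the same conjugacy classes as $\mathcal W$ and satisfies (T). Then $J_1=J$. Moreover, there is a partition $O=\bigsqcup B_j$ into $\Delta$-stable sets such that $|B_j|=|I_j|$ and $\psi_{B_j}(\delta)=m_j$ on $\Delta$.*

*Proof.* We use induction on $|J|$, the empty case being trivial. Let $n=\max|I_j|$ and $J_n=\{j\in J_1:|I_j|=n\}$. A cycle of length $n$ in $\mathcal W$ fills a part. Hence:

> $(*)$ If $(\delta,m)\in\Delta$ and $m_j=1$ for all $j\in J_n$, then $\delta$ has no negative $n$-cycle.

Suppose first that $J_n$ is empty. Then conditions (i) and (ii) of Lemma 10 hold for the projection of $\Delta$ to $\mathfrak B(O)$. Take $\theta_c$ conjugate to an unsigned permutation consisting of one $c$-cycle in each part of size at least $c$. If $\theta_c$ fixed $B$ pointwise, then $\theta_cu$ would have more cycles of length at least $c$ than there are such parts. This is impossible because $c>n/2$. So (iii) holds too, and Lemma 10 contradicts (T). Thus $J_n\neq\emptyset$.

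Let $j\in J_n$, and let $e_j\in\{\pm1\}^J$ be $-1$ at $j$ and $1$ elsewhere. For $1\le c\le n$, the group $\Delta$ contains an element $(u_c,e_j)$, where $u_c$ has one negative $c$-cycle and otherwise only positive fixed points. Let $B_j$ be the negative cycle of $u_n$. The negative cycle of any such $u_c$ meets $B_j$, since otherwise $(u_nu_c,1)$ would violate $(*)$.

Write $s_i$ for the sign change at $i$. Taking $c=1$, we see that the set of $i$ with $(s_i,e_j)\in\Delta$ is nonempty and contained in $B_j$. It is $\Delta$-stable, so it equals $B_j$. Hence $B_j$ is a $\Delta$-orbit, and every $u_c$ is supported in it.

Cycles of all lengths generate the symmetric group. So $\Delta$ contains a copy of $\mathfrak B(B_j)$, on which $m_j=\psi_{B_j}$ and the other coordinates of $m$ are $1$. The orbits $B_j$ are distinct, because $(1,e_je_{j'})\notin\mathcal W$ for $j\ne j'$. Therefore
$$\Delta=\prod_{j\in J_n}\mathfrak B(B_j)\times\Delta',$$
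where $\Delta'$ acts trivially, signs included, on these $B_j$.

We check the hypotheses for $\Delta'$ and the parts indexed by $J\setminus J_n$. Let $(\delta,m)\in\Delta'$. For each $j\in J_n$, multiply it by an $n$-cycle on $B_j$ of sign $m_j$. Applying $(*)$ to the product shows that $m_j=1$ for all $j\in J_n$. In a conjugate of the product lying in $\mathcal W$, the added cycles fill parts of size $n$, and all parts of that size have coordinate $1$. Removing these parts shows that $(\delta,m)$ lies in a class of the smaller model group.

Conversely, take an element of the smaller model group and add a negative $n$-cycle on each $I_j$ with $j\in J_n$. The result has a conjugate in $\Delta$. Elements of $\Delta'$ have no negative $n$-cycles, so those of this conjugate are the $B_j$. Its $\Delta'$-component is then in the required class.

Finally, (T) passes to $\Delta'$. Induction completes the proof. ∎

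## 7. The Galois group

**Proposition 12.** *Let $W$ be the Weyl group of the type in Proposition 9, and let $L\supseteq L_1$. For almost all $v\in\mathfrak c$, the group $H=\varphi_v(\mathrm{Gal}_L)$ is $\Gamma$-conjugate to $W$.*

*Proof.* By Propositions 5 and 9, we may assume that $\Delta=\tilde\varphi_v(\mathrm{Gal}_L)$ satisfies (T) and meets the same classes as $\widetilde W$. Conjugation does not change the $M$-coordinate, so $\Delta$ surjects onto $M$. Write $W=\prod W_j$.

Fix a $\Gamma$-orbit $O$, and let $J$ be the set of factors $j$ with $I_j\subset O$. By Lemma 7 we can write $M=M_0\times\prod_{j\in J}M_j$, where $M_j$ is the product of the coordinates in the support of $\chi_j$.

**Step 1: the components in $O$ have rank at least two.** Each $I_j$ is then a single component, and $\Delta$ fixes every $i\in O$. On $\widetilde W$, and hence on $\Delta$,
$$\#\{i\in O:z_i\ne1\}=\#\{j\in J:\chi_j(m)\ne1\}.$$
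So on $\Delta$ we have $z_i=\xi_i(m)$ for characters $\xi_i$ of $M$. By (T), every $\xi_i$ is nontrivial.

All $\xi_i$ are trivial on $M_0$. At most one is nontrivial on a given $M_j$, because a group is not the union of two proper subgroups. Since $|O|=|J|$, there is a bijection $\pi:J\to O$ such that $\xi_{\pi(j)}$ is the unique one that is nontrivial on $M_j$. In particular $\chi_j\ne1$.

Let $w\in W_j$. Choose $m\in M_j$ with $\chi_j(m)\ne1$, and an element $(z,w,m)\in\widetilde W$. It has a conjugate in $\Delta$, whose unique nontrivial $z$-coordinate in $O$ must be at $\pi(j)$. Thus $awa^{-1}\in H$ for some $a\in\Gamma$ with $aI_j=\{\pi(j)\}$.

Fix $a_j\in\Gamma$ with $a_jI_j=\{\pi(j)\}$, and write $I_j=\{i\}$. The group $W_j$ is normal in $\Gamma_i$. We have shown that $H_j=W_j\cap a_j^{-1}Ha_j$ meets every $\Gamma_i$-class of $W_j$. We claim that $H_j=W_j$.

- In types $A$ and $C$, the group $\Gamma_i$ acts on $W_j$ by inner automorphisms. A proper subgroup of a finite group misses some conjugacy class, so $H_j=W_j$.
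- In type $D_n$, we have $\Gamma_i\subset W(B_n)$ in suitable coordinates. For $n=4$, choose them so that $\Omega_i$ is the set of weights of the standard representation. The image of $H_j$ in $\mathfrak S_n$ meets every class, so it is all of $\mathfrak S_n$. Also $H_j$ contains a sign change of two coordinates. Hence $H_j=W(D_n)$.

So $H$ contains a copy of $W_j$ supported on $\pi(j)$.

**Step 2: the components in $O$ have rank one.** Map $\widetilde\Gamma$ to $\mathfrak B(O)\times\{\pm1\}^J$, using the signs $z_i$, the action on $O$, and the characters $\chi_j$. The nontrivial $\chi_j$ are independent, since their supports are disjoint. So Proposition 11 applies with $J_1=\{j:\chi_j\ne1\}$. Every $\chi_j$ is therefore nontrivial, and $O=\bigsqcup B_j$ with $|B_j|=|I_j|$ and $\psi_{B_j}=\chi_j(m)$ on $\Delta$.

Let $C\subset I_j$ be nonempty. If $C=\{i\}$, let $w\in W_j$ be the reflection in $\alpha_i$. Otherwise let $w\in W_j$ permute the roots $\alpha_i$ with $i\in C$ cyclically and fix the others. Choose $(z,w,m)\in\widetilde W$ such that $m\in M_j$, $\chi_j(m)=-1$, and $C$ is the only negative cycle in $O$.

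A conjugate of this element lies in $\Delta$. Its negative cycle must lie in $B_j$, because $\psi_{B_j}=-1$ on it. So $H$ contains, supported on $B_j$, the reflection in some $\alpha_i$ and elements inducing cycles of every length. These generate the group of all signed permutations of the roots $\alpha_i$ with $i\in B_j$. This is a copy of $W_j$.

**Step 3.** By Steps 1 and 2, $H$ contains an admissible group $W'$ with the same list of simple factors as $W$. Consider the action on the nodes of the Dynkin diagram of $R^0$. The Young subgroups $Y=W/W^0$ and $Y'=W'/W^0$ have the same number $\nu$ of orbits. Every element of $H/W^0$ is conjugate into $Y$, so it has at least $\nu$ cycles.

In any coset of $Y'$ in $H/W^0$, choose an element with fewest cycles. Each orbit of $Y'$ lies within one of its cycles, since otherwise a transposition in $Y'$ would merge two cycles. As it has at least $\nu$ cycles, its cycles are exactly the orbits of $Y'$. So it lies in $Y'$.

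Hence $H=W'$. Thus $H$ is admissible and meets the same classes as $W$. Lemma 4 finishes the proof. ∎

## 8. Proofs of the main results

### 8.1. The group W and the field k

Proposition 12 gives a group $W_{\mathfrak c}$ for each of the finitely many ray classes. Take $L$ containing all the corresponding fields $L_1$. Each $W_{\mathfrak c}$ equals $W_\lambda$, with $\lambda\in\Lambda(L)$, for infinitely many $\ell$. Apply Proposition 8(a) to places in another class $\mathfrak c'$. It shows that every element of $W_{\mathfrak c}$ is conjugate into $W_{\mathfrak c'}$. By symmetry and Lemma 4, all these groups are conjugate to one group $W$. So for every sufficiently large $L$ and almost all $v$, a suitable marking gives
$$\varphi_v(\mathrm{Gal}_L)=W.\tag{7}$$

Let $k$ be the intersection of the fields $N_v$ over all good $v$. It is Galois over $\mathbb Q$, and it is already the intersection of finitely many of them, say $N_{v_1},\dots,N_{v_s}$. Enlarge $L$ to contain these fields.

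Let $f\in\mathrm{Gal}(L/N_{v_u})$. If $\mathrm{Frob}_\lambda$ restricts to $f$, then $G_\ell$ is split, so $1\in W_\lambda F_\lambda$. By Proposition 8(a), for almost all $v$ one such $\mathrm{Frob}_\lambda$ acts trivially on $N_v$. Thus $f$ fixes $N_v\cap L$. As $f$ and $u$ vary, we obtain $N_v\cap L=k$ for almost all $v$. Together with (7), this gives
$$\varphi_v(\mathrm{Gal}_k)=W\quad\text{for almost all }v.\tag{8}$$

### 8.2. Proof of Theorem 2

By (8), for almost all $v$ the map $\varphi_v$ induces an injection $\mathrm{Gal}(k/\mathbb Q)\to N_{\Gamma^+}(W)/W$. There are finitely many such maps. Fix one, written $f\mapsto WF_f$, that occurs on a set $\mathcal V$ of positive upper density.

The normaliser of $W$ preserves its root datum. So this map defines a quasi-split reductive group $G/\mathbb Q$ with Weyl group $W$ and splitting field $k$. Part 2 of the theorem is §8.1.

For part 1, write $f$ for the restriction of $\mathrm{Frob}_\lambda$ to $k$. We compare the cosets $W_\lambda F_\lambda$ and $WF_f$.

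After discarding finitely many $\ell$, each pair $(f,W_\lambda F_\lambda)$ that occurs does so for infinitely many $\ell$. Apply Proposition 8(a) and take $v\in\mathcal V$. This shows that every element of $W_\lambda F_\lambda$ is $\Gamma$-conjugate into $WF_f$.

For the converse, use §8.1 to choose $v'_1,v'_2,\ldots\in\mathcal V$ whose fields $N_{v'_u}$ are linearly disjoint over $k$. Among the Galois elements $g$ restricting to $f$, the tuple $(\varphi_{v'_u}(g))_{u\le s}$ is uniformly distributed on $(WF_f)^s$. The proportion of tuples omitting some element of $WF_f$ is at most $|W|(1-1/|W|)^s$, which tends to zero. By Chebotarev's theorem, for a density one set of $\ell$ there is a $\lambda$ such that every element of $WF_f$ is some $\varphi_{v'_u}(\mathrm{Frob}_\lambda)$, with $\ell$ large enough for (3) to apply to $v'_u$. Each such element is $\Gamma$-conjugate into $W_\lambda F_\lambda$.

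For these $\ell$, Lemma 4 shows that the two cosets are $\Gamma$-conjugate. The unramified groups $G_\ell$ and $G_{\mathbb Q_\ell}$ thus have the same root datum with Frobenius action, so they are isomorphic. The identification preserves every $\Omega_\sigma$, and the multiplicities are independent of $\ell$ by (F1). ∎

### 8.3. Proof of Theorem 1

Take $v$ satisfying (8). By (F1), the group $W$ is transitive on each $\Omega_\sigma$. Let $E_s$ be the factor of $E$ belonging to $A_s$. Then $\mathrm{Gal}_{\mathbb Q}$ is transitive on the union of the $\Omega_{v,\sigma}$ over $\sigma\in\mathrm{Hom}(E_s,\overline{\mathbb Q})$.

By Faltings' theorem, each corresponding $U_\sigma$ occurs $m_s$ times in the Tate module of $A_s$. So the Frobenius polynomial of $A_{s,v}$ is $Q_s^{m_s}$ with $Q_s$ irreducible. The $Q_s$ are distinct because the $\Omega_{v,\sigma}$ are disjoint.

Since $X_v$ is torsion-free, $Q_s\ne x^2-p$. Honda–Tate theory over $\mathbb F_p$ [Zy1, Lemma 2.1] then gives $A_{s,v}\sim B_s^{m_s}$, where $B_s$ has Frobenius polynomial $Q_s$.

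Torsion-freeness also shows that distinct eigenvalues have distinct $n$-th powers, for every $n\ge1$. So the Frobenius polynomials of the $B_s$ remain irreducible and distinct over every $\mathbb F_{p^n}$. Hence the $B_s$ are absolutely simple and pairwise geometrically non-isogenous. ∎

### 8.4. Proof of Corollary 3

Let $L/\mathbb Q$ be Galois and contain $F$ and $k$. For almost all $v$, the algebra $\mathbb Q[\pi_v]$ is a field by §8.3, and $\mathrm{Gal}_L$ is transitive on each $\Omega_{v,\sigma}$. Identify $\pi_v$ with some $\pi\in\Omega_{v,\sigma}$.

An automorphism fixing $\pi$ fixes $\sigma$, so $\sigma(E)\subset\mathbb Q(\pi)\cap L$. On the other hand,
$$[\mathbb Q(\pi):\sigma(E)]\le|\Omega_\sigma|=[L(\pi):L]=[\mathbb Q(\pi):\mathbb Q(\pi)\cap L].$$
Thus $\mathbb Q(\pi)\cap L=\sigma(E)$. A subfield of $\mathbb Q(\pi)$ that embeds in $F$ lies in $L$, and hence in $\sigma(E)$. ∎
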